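\documentclass[11pt,reqno]{amsart}

\usepackage{amsfonts,amssymb}
\usepackage{a4wide}
\usepackage{hyperref}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lemma}[Thm]{Lemma}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\p}{\partial}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\supp}{supp}

\numberwithin{equation}{section}

\begin{document}

\title[Mean velocities that no orbit approaches]{Tonelli Hamiltonians and Finsler tori -- mean velocities that no orbit approaches}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that the Aubry--Mather theorem fails in high dimensions even if one admits all orbits, minimizing or not, and all limits of mean velocities along long orbit segments. For every Liouville number $\alpha$ and every $n\ge 54$ we construct a smooth Tonelli Hamiltonian on $T^*\T^n$, standard outside a compact set, all of whose orbits move away from the linear motion with velocity $(\alpha,0,\dots,0)$ at a linear rate. We obtain analogous examples among reversible Finsler tori and positive definite twist maps.
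\end{abstract}

\maketitle

\section{Introduction and main results}

A free particle on the torus $\T^n=(\R/2\pi\Z)^n$ moves with constant velocity, and every vector $\omega\in\R^n$ occurs as such a velocity. Now replace the kinetic energy $\frac12|p|^2$ by a {\it Tonelli Hamiltonian}, that is, by a smooth function
$$
H\colon \T\times\T^n\times\R^n\to\R,\qquad (t,q,p)\mapsto H(t,q,p),
$$
that has positive definite Hessian and superlinear growth in $p$, and a complete flow. We lift orbits to the universal cover, and say that an orbit has {\it rotation vector} $\omega$ if $q(t)/t\to\omega$.

Every rational vector is the rotation vector of a periodic orbit, as one sees by minimizing the action functional. For $n=1$ the irrational numbers occur as well, by the theorem of Aubry and Mather \cite{AL83,Ma82}. For $n\ge2$, Mather \cite{Ma91} found for every $\omega$ an invariant measure with mean velocity $\omega$. This measure need not be ergodic, however, and the minimizing orbits may miss $\omega$. One is thus led to ask whether the other orbits make up for this.

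We study a weak form of this question, in which no convergence of $q(t)/t$ is required. Say that an orbit {\it approaches} $\omega$ if there are time intervals $[s_j,t_j]$ with
\begin{equation}\label{e:approach}
t_j-s_j\to\infty\qquad\text{and}\qquad \frac{q(t_j)-q(s_j)}{t_j-s_j}\to\omega ,
\end{equation}
and that $H$ {\it avoids} $\omega$ if no orbit approaches $\omega$. An orbit whose mean velocity oscillates has no rotation vector, but approaches a continuum of vectors. Avoiding $\omega$ is therefore a stronger requirement than having no orbit with rotation vector $\omega$. Our main result is that it can be met, and even for vectors with only one irrational entry.

\begin{Thm}\label{t:main}
Let $\alpha$ be a Liouville number, let $n\ge54$, and set $\omega=(\alpha,0,\dots,0)\in\R^n$. There is a Tonelli Hamiltonian on $\T\times T^*\T^n$, equal to $\frac12|p|^2$ outside a compact set, that avoids~$\omega$. In other words, for every orbit there is an $\epsilon>0$ such that
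$$
|q(t)-q(s)-(t-s)\,\omega|\,\ge\,\epsilon\,(t-s)\qquad\text{whenever } t-s\ge1/\epsilon .
$$
\end{Thm}

In particular, $\omega$ is neither the rotation vector of an orbit or of an ergodic measure, nor a limit point of $q(t)/t$ along an orbit. Since the rational vectors are dense, $\epsilon$ must depend on the orbit.

\medskip\noindent
{\bf Extension to geodesic flows and twist maps.}
On a two-torus there are geodesics in every asymptotic direction, as Hedlund \cite{He32} proved for Riemannian metrics. In high dimensions we obtain the following.

\begin{Cor}\label{c:finsler}
Let $\alpha$ be a Liouville number, let $n\ge55$, and set $\omega=(1,\alpha,0,\dots,0)\in\R^n$.
\begin{itemize}
\item[(i)] There is a smooth reversible Finsler metric on $\T^n$ such that for no lifted geodesic $\gamma$ and no intervals with $t_j-s_j\to\infty$ the directions of $\gamma(t_j)-\gamma(s_j)$ converge to that of~$\omega$.
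\item[(ii)] There is an autonomous Tonelli Hamiltonian, equal to $\frac12|p|^2$ outside a compact set, that avoids $\omega$. For small $\tau>0$ its time-$\tau$ map is a positive definite symplectic twist map that avoids $\tau\omega$.
\end{itemize}
\end{Cor}

\noindent
{\bf Idea of the proof.}
In an integrable system with cyclic momenta $\lambda$, the invariant tori that do not drift are the critical points of an effective Hamiltonian $k(\lambda)$. In Section~\ref{s:stir} we destroy such tori by a small perturbation, provided that $k$ has two flat directions, one of them carrying the frequency $\alpha$, and a saddle in four others. In Section~\ref{s:pend} we construct a convex system whose driftless tori near the zero section supply these directions. Its remaining driftless tori include minima of $k$, to which Section~\ref{s:stir} does not apply. In Section~\ref{s:min} we remove the minima at the cost of convexity, and thus get a non-convex example. In Section~\ref{s:conv} we show that this example can be attached in a convex way to the remaining tori of Section~\ref{s:pend}. The pieces are assembled in Section~\ref{s:proof}.

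\medskip\noindent
{\bf Related works.}
Hedlund \cite{He32} gave a metric on $\T^3$ with minimal geodesics in very few directions, see also Bangert \cite{Ba90}. Boyland and Gol\'e \cite{BG96} found gaps in the speeds of the minimizers of mechanical systems on $\T^2$. These examples concern minimizers only, and Levi \cite{Le97} showed by shadowing that in Hedlund's metric non-minimizing geodesics fill the missing directions. On the positive side, Bernstein and Katok \cite{BK87} found periodic orbits with all rational rotation vectors for near-integrable convex maps and studied their limits. Gol\'e's book \cite{Go01} contains global versions and an account of the attempts to reach the irrational vectors.

We borrow several classical ideas. Section~\ref{s:stir} uses the successive conjugations of Anosov and Katok \cite{AK70}, applied to skew products as in Furstenberg \cite{Fu61}. The starting point of Section~\ref{s:pend} is a Hamiltonian of the form $\frac12|p|^2+p\cdot X(q)$, introduced by Ma\~n\'e \cite{Mn92}, which we adjust by Abel's inversion formula.

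\medskip\noindent
{\bf Outlook.}
The number $54$ is what the construction gives, and we do not expect it to be optimal. The proof uses both the Liouville property and the freedom to localize perturbations in the momenta. It says nothing about Diophantine vectors, Riemannian metrics, or analytic Hamiltonians.

\medskip\noindent
{\bf Conventions.}
Hamiltonians and coordinate changes are smooth and $2\pi$-periodic in time. Given an orbit and intervals as in \eqref{e:approach}, we write $\av{g}$ for the limit of the averages of $g$ over these intervals, passing to a subsequence if necessary. Along each orbit, our coordinate changes move the lifted angles by a bounded amount, and so do not affect \eqref{e:approach}. We fix an even function $\chi\colon\R\to[0,1]$ with support in $(-1,1)$ and $\chi=1$ on $[-\frac12,\frac12]$. A function is {\it flat} at a point if it vanishes there to infinite order.

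\section{Stirring with a Liouville frequency}\label{s:stir}

In this section the phase space is $\T^2\times\R^2$ with coordinates $(y,P)$. The Hamiltonians depend on parameters $a,T\in\C=\R^2$, which will later be conserved momenta. We write $a\cdot T$ for the Euclidean product and set $r=|a|$.

\begin{Prop}\label{p:stir}
There are smooth functions $f_1,f_2\colon\R\to\R$, flat at $0$ and with $sf_i'(s)>0$ for $s\neq0$, with the following property. If $0<|c_1|=|c_2|\le1$, there is a smooth family $F_\rho(t,y,P,a,T)$, defined for small $\rho>0$, such that
\begin{itemize}
\item[(i)] $F_\rho$ is supported in $\{|P|,|a|,|T|\le\rho\}$, and $F_\rho$ and all its derivatives, including those in $\rho$, are $O(\rho^\infty)$;
\item[(ii)] for no $a,T$ does the Hamiltonian
$
\cH=\alpha P_1+c_1f_1(P_1)+c_2f_2(P_2)+a\cdot T+F_\rho
$
have a solution with
\begin{equation}\label{e:three}
\av{\dot y}=(\alpha,0),\qquad \av{\p_T\cH}=0,\qquad \av{\p_a\cH}=0 .
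\end{equation}
\end{itemize}
\end{Prop}

The function $F_\rho$ will contain the term $\varepsilon\,T\cdot e^{iy_2}$, so that the second condition reads $a+\varepsilon\av{e^{iy_2}}=0$. We shall keep $y_2$ at rest if $a=0$, and otherwise stir it so well that $|\av{e^{iy_2}}|<|a|$. Most of the work goes into arranging that the third condition forces $T=0$.

\subsection{The profiles}
The Bessel function $S(\kappa)=\frac1{2\pi}\int_0^{2\pi}e^{i\kappa\sin\theta}\,d\theta$ is a diffeomorphism $(0,\kappa_*]\to[0,1)$, where $\kappa_*$ is its first zero. Fix $k\ge1$ and let $I_k=[2^{-k-1},2^{-k}]$. Choose $\beta\colon\R^2\to[0,1]$ with $\beta(u_1,\ell)=1$ for $|u_1|\le\frac12$, $\ell\le-1$, and with support in $\{|u_1|<1,\ \ell<0\}$. Choose non-increasing functions $\gamma(r)$ and $\gamma_1(r)$, the first passing from a value $\gamma_0<1$ to $0$ inside the right half of $I_k$, the second from $1$ to $0$ inside the left half. Set
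$$
\kappa(u_1,\ell,r)=S^{-1}(\gamma\beta)-\gamma_1S^{-1}(\gamma_0)\,\beta,
\qquad
\Psi(u,r)=u_2\,\kappa\bigl(u_1,L^{-1}\log|u_2|,r\bigr).
$$
Then $\Psi$ is smooth. It equals $\kappa_*u_2$ for $r\ge2^{-k}$ and also outside the {\it core} $\{|u_1|,|u_2|<1\}$, and for $r\le2^{-k-1}$ it vanishes near $u=0$. Moreover, $\p_2\Psi=\kappa+O(1/L)$ and $\p_r\p_2\Psi=\p_r\kappa+O(1/L)$.

Let $I'$ be the compact set of those $r$ for which $\sup|\p_r\kappa|\ge\frac14$. We take $\gamma_0$ so close to $1$ that $I'$ lies in the right half of $I_k$. On $I'$ we then have $\kappa\ge S^{-1}(\gamma_0)>0$, and $\Gamma:=-\gamma'/\gamma$ is bounded and non-negative.

\begin{Lemma}\label{l:av}
If $L$ is large, then for all $r\in I'$, $u_1\in\R$ and $\cT\in\C$, every solution of
\begin{equation}\label{e:model}
\frac{dy_2}{d\theta}=\p_2\Psi\,\cos\theta,\qquad \frac{du_2}{d\theta}=\operatorname{Im}\bigl(\overline{\cT}e^{iy_2}\bigr)
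\end{equation}
satisfies
$\bigl|\frac1{2\pi}\int_0^{2\pi}(i\,\p_r\p_2\Psi\,\sin\theta+\Gamma)\,e^{iy_2}\,d\theta\bigr|\le\frac14$.
\end{Lemma}

\begin{proof}
Take any sequence of solutions with $L\to\infty$, and let $M=|\cT|+\max|u_2|$. If $M=0$, then $\kappa$ and $\p_r\kappa$ are constant along the solution. Otherwise we may assume that $\cT/M$ converges, that $y_2$ converges uniformly, and that $u_2/M$ converges in $C^1$ to a function $v$. If $\cT/M\to0$, then $v=\pm1$. If not, $v'$ has finitely many zeros, because the lower bound on $\kappa$ makes the limit of $y_2$ piecewise strictly monotone. In both cases $v$ has finitely many zeros, so that $L^{-1}\log|u_2|=L^{-1}\log M+o(1)$ almost everywhere.

Up to an error $o(1)$ we may therefore freeze the arguments of $\kappa$ and $\p_r\kappa$. Then $y_2=y_2(0)+\kappa\sin\theta$, and the integral becomes
$$
e^{iy_2(0)}(\p_r+\Gamma)\,S(\kappa)=e^{iy_2(0)}(\gamma'+\Gamma\gamma)\,\beta=0 . \qedhere
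$$
\end{proof}

We fix such an $L$, large enough that also $|\p_r\p_2\Psi|\le\frac12$ for $r\notin I'$. Let $S_m$ be the Fourier coefficients of $e^{i\kappa_*\sin\theta}$, and put
$$
C_0=1+\sup|\p_r\Psi|,\qquad R=2+4C_0\sum_m|S_m| .
$$
The $k$-th profile is $\Psi_k=\chi(u_1/2R)\,\chi(u_2/2R)\,\Psi$.

\subsection{The construction}
The $k$-th step uses a scale $\sigma=\sigma_k$ and a fraction $p/q=p_k/q_k$, these fractions being distinct. Set
$$
\delta=q\alpha-p,\qquad \theta=qy_1-pt,\qquad u=(P_1/\sigma,\;q^2P_2/\sigma),\qquad \zeta=1-\chi(2^{k-1}\rho),
$$
and define subsets of the $P$-plane by
$$
Q_k=\{|u_1|,|u_2|\le2R\},\qquad \Sigma_k=\{|u_1|\le2,\ 1\le|u_2|\le R\}.
$$
We take $\sigma_k$ so small that $Q_k$ lies in $\{|P|\le2^{-k-1}\}$ and in the neighbourhood of $0$ on which $\Psi_{k-1}$ vanishes for $r\le2^{-k}$. For large $q$, the generating function $y\cdot P'-\zeta\sigma q^{-2}\Psi_k(u',r)\sin\theta$ defines a symplectic change of coordinates supported in $Q_k$:
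\begin{equation}\label{e:change}
\begin{aligned}
u_1'&=u_1+\zeta q^{-1}\Psi_k\cos\theta, &\qquad u_2'&=u_2,\\
y_1'&=y_1-\zeta q^{-2}\p_1\Psi_k\sin\theta, & y_2'&=y_2-\zeta\,\p_2\Psi_k\sin\theta .
\end{aligned}
\end{equation}
We perform these changes one after the other, so that the primed coordinates of step $k$ are the unprimed ones of step $k+1$. Given a function $f(P)$, let $\cH_k$ be the Hamiltonian that reads $\alpha P_1'+f(P')$ after $k$ steps. In the coordinates of step $k$ we compute
$$
D_k:=\cH_k-\cH_{k-1}=\zeta\,\frac{\sigma\delta}{q^2}\,\Psi_k(u',r)\cos\theta+f(P')-f(P).
$$

The denominators and tolerances $\eta_k>0$ are chosen in the order $\eta_0,q_1,\eta_1,q_2,\dots$. The function $f$ is chosen last, subject to $\|f\|_{C^{k+1}(Q_k)}\le\eta_k$. All norms include the derivatives in $t$, $a$ and $\rho$. In each of the coordinate systems used so far, the $C^k$-norm of the first term of $D_k$ is at most $|\delta_k|$ times a polynomial in $q_k$. Since $\alpha$ is Liouville, we can make this norm smaller than $\eta_{k-1}$ with $q_k$ arbitrarily large. We take $q_k$ so large that the errors $O(1/q)$ below, whose constants depend only on $\Psi_k$, are negligible. We let the $\eta_k$ decrease so fast that the following hold.
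\begin{itemize}
\item[(a)] $\eta_k\le e^{-k^2}$, and $\|D_k\|_{C^k}\le e^{-k^2}$ in the original coordinates.
\item[(b)] On $Q_k$, the functions $f(P')$ and $\sum_{j>k}D_j$ have $C^1$-norm at most $\sigma_k|\delta_k|/q_k^3$ in both coordinate systems of step $k$.
\item[(c)] If $\dot\theta_j=\delta_j$, $\kappa\in[0,\kappa_*]$ and $|\dot g|\le\sum_{j>k}\eta_j$, then
$|\av{e^{i(\kappa\sin\theta_k+\kappa_*\sin\theta_{k+1}+g)}}|<2^{-k-1}$.
\end{itemize}
Condition (c) can be met because $\delta_k/\delta_{k+1}$ is irrational and $S(\kappa_*)=0$, so that for constant $g$ the averages tend to $0$ uniformly.

To define $f$, choose cut-off functions $\chi_k$ equal to $1$ near $\Sigma_k$ and supported in $Q_k\setminus Q_{k+1}$, away from $\{P_2=0\}$. We set
$$
f(P)=c_1f_1(P_1)\Bigl(1-\sum_k\zeta_k\chi_k(P)\Bigr)+c_2f_2(P_2).
$$
Here $f_2$ is affine on each of the intervals $1\le\pm u_2\le R$ of each step, and so flat that it obeys half the required bounds. Such a function is obtained by adding, with rapidly decreasing coefficients, countably many functions that vanish near $0$, are non-decreasing in $|P_2|$ and are affine on these intervals. We then take $f_1$ so flat that $f$ and the terms $\zeta_k\chi_kf_1$ obey the bounds and that $\p_2f\neq0$ on the supports of the $\chi_k$. Thus $\nabla f\ne0$ for $P\ne0$, and on each component of $\Sigma_k$ the function $f$ is an affine function of $P_2$ if $\zeta_k=1$. Finally, with $\varepsilon=e^{-1/\rho}$, we put
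$$
F_\rho=\chi\bigl(\tfrac{|a|}\rho\bigr)\,\chi\bigl(\tfrac{|T|}\rho\bigr)
\Bigl[\,\sum_k\bigl(D_k-c_1\zeta_k\chi_kf_1\bigr)+\varepsilon\,\chi\bigl(\tfrac{|P|}\rho\bigr)\,T\cdot e^{iy_2}\Bigr].
$$
The $k$-th summand vanishes for $\rho\le2^{-k}$. Hence (i) follows from (a).

\subsection{Proof of assertion (ii)}
Assume that \eqref{e:three} holds. By (i) we have $|a|,|T|<\rho/2$, and so
\begin{equation}\label{e:E1}
a+\varepsilon\,\av{\chi(|P|/\rho)\,e^{iy_2}}=0 .
\end{equation}
In particular $r\le\varepsilon\le\rho/4$. If $r\in I_k$, it follows that $\zeta_j=1$ for all $j\ge k$.

\medskip\noindent
{\bf Step 1: $T=0$.}
Unless $r$ is interior to some $I_k$, we have $\p_a\cH=T$ and are done. So let $r$ be interior to $I_k$. The steps $j\ne k$ are then locally independent of $r$, and those with $j<k$ are the identity on $Q_k$. The last equation in \eqref{e:three} and (b) show that
$$
\cT:=\frac{\varepsilon q^2T}{\sigma\delta}\qquad\text{satisfies}\qquad|\cT|\le C_0 .
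$$
In the primed coordinates of step $k$ the Hamiltonian is
\begin{equation}\label{e:primed}
\alpha P_1'+f(P')+\sum_{j>k}D_j+a\cdot T+\varepsilon\chi\,T\cdot e^{iy_2},
\end{equation}
where the first three terms do not depend on $a$, and $\chi=1$ on $Q_k$. A coordinate change alters $\p_a\cH$ by the time derivative of a bounded function. Hence
$T+\varepsilon\,(T\cdot\av{\p_re^{iy_2}})\,a/r=0$, where $\p_r$ is taken at fixed primed coordinates. Assume now that $T\ne0$. Then $T$ is parallel to $a$, and
\begin{equation}\label{e:E2}
1+\varepsilon\,\frac ar\cdot\av{\p_re^{iy_2}}=0 .
\end{equation}
By \eqref{e:change}, $\p_ry_2=\p_r\p_2\Psi_k\sin\theta+O(1/q)$, and this derivative vanishes if $u'$ is outside the core. Therefore $r\in I'$, and the solution meets the core.

We claim that it stays in the box $\{|u_1'|<2,\ |u_2'|<R\}$ for all times. Inside this box but outside the core, the terms $D_j$ with $j>k$ vanish, so \eqref{e:primed} depends on $t$ and $y_1'$ only through $qy_1'-pt$. The quantity
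$\frac\delta qP_1'+f(P')+\varepsilon\,T\cdot e^{iy_2}$
is thus conserved, and $u_1'$ varies by $O(1/q)$ between two visits to the core. On $\Sigma_k$ we have $\dot\theta=\delta$, while $\dot y_2'$ is a constant of modulus at most $|\delta|/2$, and
$$
\frac{du_2'}{d\theta}=\operatorname{Im}\Bigl(\overline{\cT}e^{iy_2'}\sum_{m\ne0}S_me^{im\theta}\Bigr),
$$
since $S_0=S(\kappa_*)=0$. Integrating term by term, we see that $u_2'$ varies by at most $4C_0\sum|S_m|=R-2$ during a stay in $\Sigma_k$. The claim follows.

In the box, we write Hamilton's equations in the unprimed coordinates. By (b),
$$
\frac{\dot\theta}\delta=1+O(1/q),\quad
\frac{\dot u_1}\delta=O(1/q),\quad
\frac{\dot y_2}\delta=\p_2\Psi_k\cos\theta+O(1/q),\quad
\frac{\dot u_2}\delta=\operatorname{Im}\bigl(\overline{\cT}e^{iy_2}\bigr).
$$
During each turn of $\theta$ the solution is therefore $O(1/q)$-close to a solution of \eqref{e:model}, and Lemma~\ref{l:av} yields
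$|\av{\p_re^{iy_2}}+\Gamma\av{e^{iy_2}}|\le\frac12$.
By \eqref{e:E1}, the left hand side of \eqref{e:E2} is then at least $1+\Gamma r-\frac12>0$. This contradiction shows that $T=0$.

\medskip\noindent
{\bf Step 2: Conclusion.}
Since $T=0$, the Hamiltonian is $\lim\cH_k$. The changes \eqref{e:change} preserve $P_2$, and also $P_1$ where $P_2=0$. A solution through a point with $P\ne0$ hence lies outside the supports of all late steps, and has mean velocity $(\alpha,0)+\nabla f(P')\ne(\alpha,0)$. Therefore $P\equiv0$, and so
$$
\dot y_1=\alpha,\qquad \dot y_2=\sum_j\zeta_j\,\delta_j\,\p_2\Psi_j(0,r)\cos\theta_j .
$$
If $r=0$, then $y_2$ is constant, contradicting \eqref{e:E1}. If $r\in I_k$, the terms with $j<k$ vanish and $\p_2\Psi_{k+1}(0,r)=\kappa_*$. Then (c) gives $|\av{e^{iy_2}}|<r$, again contradicting \eqref{e:E1}. Proposition~\ref{p:stir} is proved. \qed

\section{A pendulum with two cyclic variables}\label{s:pend}

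On $T^*\T^3$, with angles $(x,y_1,y_2)$ and momenta $(p,\lambda_1,\lambda_2)$, consider the Tonelli Hamiltonian $\frac12p^2+V$, where
$$
V(x,\lambda)=-\lambda_1\cos x-\lambda_2\sin x+\epsilon\lambda_1+\tfrac12|\lambda|^2
$$
and $\epsilon>0$ is small. For each $\lambda\ne0$ this is a pendulum in $(x,p)$. For a librating orbit let $2\pi J$ be the enclosed area. The energy is a smooth function $k(J,\lambda)$, and the rotation vector is $(0,\nabla k)$. Here and below, $\nabla$, $\p_1$, $\p_2$ and critical points of $k$ refer to the variable $\lambda$. Over contractible sets of $\lambda$ we have symplectic coordinates $(z,Y,\lambda)$, smooth also at the centre, with $z\in\C$, $J=\frac12|z|^2$ and $Y-y$ a function of $(x,p,\lambda)$; see \cite{El90}.

\begin{Lemma}\label{l:pend}
There is a Tonelli Hamiltonian $H_0(x,p,\lambda)$, equal to $\frac12p^2+V$ outside a compact set and having the phase portrait of a pendulum for each $\lambda\ne0$, with the following properties.
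\begin{itemize}
\item[(i)] The orbits that approach $0$ are the librating orbits with $(J,\lambda)\in Z:=\{\nabla k=0\}$.
\item[(ii)] There are $A_1<A_2$ such that $|\lambda|<2$, $|\lambda_2|<|\lambda_1|$ and $J^2<A_1|\lambda_1|$ on $Z$, while all $(J,\lambda)$ with $J^2\le A_2|\lambda_1|\neq0$ are librating. On each half $Z\cap\{\pm\lambda_1>0\}$, the angle $x$ stays in a fixed proper closed arc.
\item[(iii)] Near $\lambda=0$ the set $Z$ consists of two {\rm ends} $\{0<J\le J_*,\ \lambda/J^2\in\sigma_\pm(J^2)\}$. The $\sigma_\pm$ are segments of positive length, parallel to the $\lambda_2$-axis and centred on the $\lambda_1$-axis, that depend smoothly on $J^2\in[0,J_*^2]$.
\item[(iv)] Near the ends, $k/J^2$ is a smooth function of $(J^2,\lambda/J^2)$, up to $J=0$, whose second derivative in $\lambda_1/J^2$ is negative. On the {\rm ridge} $\{\p_1k=0\}$ near each end, $\lambda_2\,\p_2k$ has a constant non-zero sign off $Z$.
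\end{itemize}
\end{Lemma}

\begin{proof}
Let $\cI(e)$ be the action of the pendulum $\frac12p^2-\cos x$ at energy $e\in[-1,1]$, and let $D(e)$ be the time average of $-\cos x$. Since the period increases with $e$,
$$
D=e-\frac{\cI}{2\cI'},\qquad D'=\frac12+\frac{\cI\,\cI''}{2\cI'^2}>0 .
$$
Thus $D$ increases from $-1$ to $1$ and has a simple zero $e_0\in(0,1)$. Write $e_0=-\cos x_0$ with $\frac\pi2<x_0<\pi$. For $\frac12p^2+V$, the librating orbits and the separatrices have the drift
\begin{equation}\label{e:drift}
\av{\dot y}=\bigl(D(e)+|\lambda|\bigr)\frac\lambda{|\lambda|}+(\epsilon,0).
\end{equation}

We now allow a variable mass. For $p^2/2m(x)^2+V$ at energy $E>0$ and $\lambda=El$ we have $J=\sqrt E\,j(l)$, where
$$
j(l)=\frac{\sqrt2}\pi\int m\,U_+^{1/2}\,dx,\qquad U=1+l_1\cos x+l_2\sin x-\epsilon l_1-\tfrac E2|l|^2 .
$$
The orbits without drift are the critical points of $j$. The formula for $j$ makes sense for all small $|E|$, and the constants $c,C$ below do not depend on $E$, $\epsilon$ or $\eta$.

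Let $j_0$ belong to $m=1$. For $\epsilon=E=0$ we have $j_0=|l|^{1/2}\cI(1/|l|)$, which has a non-degenerate minimum along the circle $|l|=1/e_0$, since $D'(e_0)>0$. In general, $j_0$ is a function of $1-\epsilon l_1$ and $|l|$, with positive derivative in the first argument. Near that circle it therefore has exactly two critical points $(\Lambda_\pm,0)$, at which $\p_1^2j_0\ge c$ and $0<|\p_2^2j_0|\le C\epsilon$.

Near either point $(\Lambda,0)$, write the ridge $\{\p_1j_0=0\}$ as $(g_0(s),s)$, and let $h_0(s)$ be the value of $\p_2j_0$ on it. Then $g_0$ is even and $h_0$ has a simple zero at $0$. Take $\chi_1\ge0$ vanishing exactly on $[-1,1]$ and equal to $1$ outside $[-2,2]$. For $\eta\ll\epsilon$ put
$$
l(s)=\bigl(\Lambda+\chi_1(s/\eta)(g_0(s)-\Lambda),\,s\bigr),\qquad
d(s)=\bigl(0,\chi_1(s/\eta)h_0(s)\bigr)-\nabla j_0(l(s)).
$$
Then $d$ is supported in $|s|\le2\eta$, and $|d'|\le C\epsilon$. We look for $m=1+n$ such that $\nabla(j-j_0)=d$ along both curves $l(s)$ for $|s|\le3\eta$.

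The orbits belonging to $(\Lambda_\pm,0)$ have four distinct turning points, near $\pm x_0$ and $\pi\pm x_0$. At the $\iota$-th one let $\xi$ be the signed distance from it, increasing outwards, and let $\xi_\iota(l)$ be the turning point for nearby $l$. We take $n=\sum n_\iota$ with $n_\iota$ supported in $|\xi|\le c$. Abel's operator $Ig(\xi)=\int_{-\infty}^\xi g(\xi')(\xi-\xi')^{-1/2}d\xi'$ satisfies $I^2g'=\pi g$. Near a turning point, $U$ is $\xi_\iota(l)-\xi$ times a smooth positive function. Near $(\Lambda_\pm,0)$ we thus have
\begin{equation}\label{e:abel}
\nabla(j-j_0)(l)=\sum_\iota\mathbf a_\iota(l)\,(In_\iota)(\xi_\iota(l))+\cR n(l),
\end{equation}
where the sum runs over the two turning points in question. The $\mathbf a_\iota$ are positive multiples of $\nabla_lU$ at these points, and they form a basis because $\cos x_0\sin x_0\ne0$. The kernel of $\cR$ is a sum of smooth functions and smooth multiples of $(\xi_\iota(l)-\xi)_+^{1/2}$, whence
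$$
\|\cR n\|_{C^0}\le C\|n\|_{L^1},\qquad\|\cR n\|_{C^1}\le C\|n\|_{C^0}.
$$

Let $\mathbf e(s)$ be an $\R^2$-valued $C^1$-function on the two curves, supported in $|s|\le6\eta$. Define $\varphi_\iota$ by $\sum_\iota\mathbf a_\iota\,\varphi_\iota(\xi_\iota)=\mathbf e$ along the curves, and set $n_\iota=\frac1\pi\chi(\xi/c)\,I\varphi_\iota'$. Then $In_\iota=\varphi_\iota$ for $\xi\le c/2$. As $\varphi_\iota$ is supported in $|\xi|\le C\eta$,
$$
\|n\|_{C^0}\le C\eta^{1/2}\|\mathbf e'\|_{C^0},\qquad\|n\|_{L^1}\le C\eta^{3/2}\|\mathbf e'\|_{C^0}.
$$
For small $\eta$, the equation
$$
\mathbf e(s)=d(s)-\chi(s/6\eta)\,\cR n(l(s))
$$
is therefore solved by contraction, and $\|\mathbf e'\|_{C^0}\le C\epsilon$. The operator $\mathbf e\mapsto\cR n$ has order $-1$. Hence $\mathbf e$ is smooth, and the linear equation is invertible in every H\"older class, uniformly in $E$. Taking difference quotients we see that $\mathbf e$ is also smooth in $E$.

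By \eqref{e:abel}, $j-j_0$ has $C^2$-norm at most $C\epsilon$ near $(\Lambda_\pm,0)$, so $\p_1^2j\ge c/2$ there. For $|s|\le3\eta$ the ridge of $j$ is $l(s)$, and $\p_2j=\chi_1(s/\eta)h_0(s)$ on it. For $|s|\ge3\eta$ we have $\nabla(j-j_0)=O(\eta^{3/2})$ along $l(s)$, and so $\p_2j=h_0(s)+O(\eta^{3/2})$ on the ridge, which has the sign of $h_0(s)$. The critical set of $j$ near $(\Lambda_\pm,0)$ is thus the segment $\{l_1=\Lambda_\pm,\ |l_2|\le\eta\}$.

It remains to build $H_0$ from $m(x,E)$. Near $\{p=0,\lambda=0\}$ define $H'$ implicitly by $H'=p^2/2m(x,H')^2+V$. It differs from $H''=p^2/2m(x,0)^2+V$ by terms of third order in $(p,\lambda)$. With $\varrho=|(p,\lambda)|$ we set
$$
H_0=\tfrac12p^2+V+\chi(\varrho)\bigl(H''-\tfrac12p^2-V\bigr)+\chi(\varrho/\varrho_0)(H'-H'').
$$
If first $\eta$ and then $\varrho_0$ are small, $H_0$ is Tonelli, and
$$
H_0-V=\tfrac12p^2(1+o(1)),\qquad\p_pH_0=p\,(1+o(1)),\qquad\nabla H_0=\nabla V+o(1).
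$$
Hence \eqref{e:drift} holds for $H_0$ up to a uniform error $o(1)$. Rotating orbits have $\av{\dot x}\ne0$, and the orbits with $p=0$, $\lambda=0$ have the drift $(\epsilon-\cos x,-\sin x)\ne0$. On the other orbits the drift can vanish only if $\lambda$ is almost parallel to the $\lambda_1$-axis and $D(e)+|\lambda|=\mp\epsilon+o(1)$. In particular, $e$ stays away from $1$. Since $J^2=(1+o(1))\,\cI(e)^2|\lambda|$, this gives (i) and (ii). For small $\lambda$ it also shows that $E>0$ and that $\lambda/E$ is close to $(\Lambda_\pm,0)$. There $H_0=H'$, and solving $J^2=E\,j(\lambda/E)^2$ for $E/J^2$ we obtain (iii) and (iv).
\end{proof}

Near the ends we use the angles $Y$ given by the generating function $\int p\,dx+\lambda\cdot y$. Rescaling $p$ by $J$ and $\lambda$ by $J^2$ shows that every derivative of $J$ and $Y$ with respect to the original coordinates is bounded there by a power of $1/J$. We shall use the following consequence.

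\medskip
\begin{itemize}
\item[$(*)$] Let $G$ be a function of $(J,Y,\lambda)$, supported where $\lambda/J^2$ is near $\sigma_\pm$, which together with all its derivatives is $O(J^\infty)$. Then $G$ extends smoothly by zero over $\{p=0,\ \lambda=0\}$.
\end{itemize}

\section{Removing the minima}\label{s:min}

We first record how to truncate at infinity. For large $R$ we may multiply $V-\frac12|\lambda|^2$ by $\chi(|\lambda|/R)\chi(p/R)$. This changes the Hessian in the momenta by $O(1/R)$. It creates no orbit that approaches $0$: for large $\lambda$ we have $\dot y=\lambda+O(1)$, and for bounded $\lambda$ and large energy $|\dot x|$ is large. For products we use the next lemma.

\begin{Lemma}\label{l:trunc}
Split the variables into blocks $(q^i,p^i)$, and let $h=\sum h_i(p^i)$, where the $h_i$ are quadratic polynomials with positive definite Hessian. Assume that $H$ avoids $\omega$, and that $H-h$ does not depend on $(q^i,p^i)$ where $|p^i|$ is large. Then for large $R$,
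$$
h+\prod_i\chi(|p^i|/R)\,(H-h)
$$
avoids $\omega$, and it is Tonelli if $H$ is.
\end{Lemma}

\begin{proof}
The function $H-h$ and its derivatives are bounded. If $|p^i|\ge R/2$ at some time, then $p^i$ is constant and $\dot q^i=\nabla h_i(p^i)+O(1/R)$ stays far from $\omega^i$. All other orbits are orbits of $H$. Up to $O(1/R)$, the new Hessian is a convex combination of those of $h$ and $H$.
\end{proof}

The set $Z$ contains minima of $k(J,\cdot)$, for instance the minimum of $H_0$. We shall drain them through a canyon in the $\lambda$-plane. A proper function on the plane that is bounded below cannot lose its minimum in this way. But inside a resonance we can move a disc of invariant circles off itself, and so let the canyon run out on a second sheet.

\begin{Lemma}\label{l:min}
There is a time-periodic Hamiltonian $H_1$ on $T^*\T^3$, equal to $\frac12(p^2+|\lambda|^2)$ outside a compact set and to $H_0$ near the zero section, with the following property. The orbits that approach $0$ lie in invariant regions on which, in time-periodic coordinates $(z,Y,\lambda)$, the Hamiltonian is a function $\hat k(J,\lambda)$. Apart from the two ends, the critical set of $\hat k$ is compact, and $\p_1^2\hat k<0$ on all of it.
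\end{Lemma}

\begin{proof}
We treat the half-plane $\lambda_1>0$. The other one is treated in the same way, and then we truncate as above. Let $J<J_0$ on $Z$, set $J_1=J_0+1$, and fix $L\ge3$ with $(18J_1)^2<A_1L$. Note that $\p_1k>0$ for $\lambda_1\ge L$.

\medskip\noindent
{\bf The resonance.}
On the box $\{J\le17J_1,\ L+1\le\lambda_1\le L+11,\ |\lambda_2|\le12\}$ we replace $k$ by
$$
\tilde k=\nu J+\varsigma(\lambda_1)+\nu\,b_0(J)\,b_1(\lambda_1).
$$
Here $\nu$ is a large integer, $b_0\ge\max\{J_1-J,0\}$ vanishes for $J\ge2J_1$, and $b_1$ falls from $1$ to $0$ on $[L+1,L+2]$. Further, $\varsigma(L+1)=C-\nu J_1$ where $C$ exceeds the maximum of $k$ on the box, and $\varsigma$ increases so steeply that $\p_1\tilde k>0$. We have $\tilde k>k$ on the face $\lambda_1=L+1$, and $k\to\infty$ as $\lambda_1\to\infty$. We can therefore join $\tilde k$ to $k$ monotonically in $\lambda_1$, and then by convex combination in $(J,\lambda_2)$. In this way $\tilde k=k$ outside a compact subset of $\{J<18J_1,\ \lambda_1>L\}$, and still $\p_1\tilde k>0$ for $\lambda_1\ge L$. Since $J_1>J_0$, we can take $\nu$ so large that
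\begin{equation}\label{e:low}
\varsigma(L+1)+3<\inf_Z\,(k-\nu J).
\end{equation}

\noindent
{\bf The second sheet.}
Choose $\lambda_*>0$ such that $Z\cap\{0<\lambda_1\le2\lambda_*\}$ lies in an end. Consider a smooth U-shaped curve in the $\lambda$-plane. Its first leg runs straight from $(\lambda_*,0)$ to $(L+3,0)$, its bend is close to the right half circle from there to $(L+3,8)$, and its second leg runs straight back to $(L+1,8)$. Let $u\in[0,u_*]$ be the arc length and $v\in[-3,3]$ the normal coordinate on an embedded strip around the curve.

Choose $c(u)$ with values in $[0,3\sqrt{2J_1}]$, equal to $0$ on the first leg and to $3\sqrt{2J_1}$ on the second. Let $R_t$ be the flow of $\nu J$ on $\C$, which is $2\pi$-periodic. Over the strip we introduce a new coordinate $z'$ by $z=R_t(z'+c(u))$, completed symplectically by a bounded change of $Y$. From now on $J$ stands for $\frac12|z'|^2$, and
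$$
\cN=\{(J,\lambda)\mid\lambda\text{ in the strip},\ J\le J_1,\ J^2\le A_2\lambda_1\}.
$$
On the second leg, the disc $\{J\le J_1\}$ lies in the annulus $4J_1\le\frac12|z|^2\le16J_1$, where $b_0=0$. On the bend $b_1=0$. In the new coordinates the Hamiltonian on $\cN$ is therefore a function $k^*(J,\lambda)$, namely $\tilde k-\nu J$ on the first leg and $\varsigma(\lambda_1)$ elsewhere. Its critical points are those of $Z$.

\medskip\noindent
{\bf The canyon.}
On $\cN$ consider
$$
\ell=\ell_0(u)+\ell_1(v)+\ell_2(J)+\ell_3(J^2/\lambda_1).
$$
We take $\ell_0'<0$ with $\ell_0(0)$ large. The functions $\ell_1,\ell_2,\ell_3\ge0$ vanish for $|v|\le2$, $J\le J_0$ and $J^2/\lambda_1\le A_1$, respectively, and are large at $|v|=3$, $J=J_1$ and $J^2/\lambda_1=A_2$. Also, $\ell_3'\ge0$. By \eqref{e:low} we can arrange that
\begin{itemize}
\item $\ell>k^*+1$ on all faces of $\cN$ other than $\{J=0\}$, including $\{u=u_*\}$;
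\item $\ell<k^*-1$ on $Z\cap\{\lambda_1\ge2\lambda_*\}$.
\end{itemize}
Note that $\p_u\ell<0$ everywhere. Let $\psi$ be a smooth function with $\psi(s)=s$ for $s\le-1$, $\psi(s)=0$ for $s\ge1$, and $\psi''<0$ in between. For small $\tau>0$ we replace $k^*$ by the smoothed minimum
$\hat k=k^*+\tau\psi\bigl((\ell-k^*)/\tau\bigr)$.
By the first item this defines a smooth Hamiltonian. We have
$$
\nabla\hat k=(1-\psi')\nabla k^*+\psi'\nabla\ell,\qquad
\p_1^2\hat k=(1-\psi')\,\p_1^2k^*+\psi'\,\p_1^2\ell+\frac{\psi''}\tau(\p_1\ell-\p_1k^*)^2 .
$$

Take a convergent sequence of critical points of $\hat k$ with $\tau\to0$, along which $\psi'$ converges to some $\pi_0\in[0,1]$. Since $\nabla\ell\ne0$, we have $\pi_0<1$. If $\pi_0=0$, the limit point lies in $Z$ and satisfies $\ell\ge k^*$. It thus lies in the end, where $\p_1^2k^*<0$. If $0<\pi_0<1$, then at the limit point $\nabla k^*$ and $\nabla\ell$ are non-zero and point in opposite directions. Now $\p_1\ell\ne0$ on the first leg and $\p_1k^*\ne0$ elsewhere. Hence $\p_1\ell\ne\p_1k^*$, and the last term tends to $-\infty$. In both cases $\p_1^2\hat k<0$ eventually. The lemma follows.
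\end{proof}

We can now give a first example, which is not yet convex.

\begin{Prop}\label{p:K}
There is a Hamiltonian $K$ on $\T\times T^*\T^{10}$, with momenta $\mu$, that equals $\frac12|\mu|^2+\alpha\mu_1$ outside a compact set and avoids $\omega_0=(\alpha,0,\dots,0)$.
\end{Prop}

\begin{proof}
Take the product of $T^*\T^2$ with the Hamiltonian $\alpha P_1+f_1(P_1)+f_2(P_2)$, of two copies of $H_1$, and of two rotors $\frac12b_1^2+\frac12b_2^2$. We may assume that $f_i(s)=\frac12s^2$ for large $|s|$.

By the Morse lemma with parameters, near the critical set of $\hat k$ we can replace $\lambda_1$ by a coordinate $w$ such that
$$
\hat k=k^\circ(J,\lambda_2)-\tfrac12w^2 .
$$
Near the ends, $w/J$ is a smooth function of $(J^2,\lambda/J^2)$. Let $\Lambda\neq0$ be the value of $\lambda_1$ on the ridge $\{w=0\}$. Let $\vartheta$ be a cut-off function on the ridge that equals $1$ near the critical set, and that for small $\lambda$ depends only on $\lambda_2/J^2$. Using superscripts for the two copies, we put $w=(w^1,w^2)$ and
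\begin{equation}\label{e:aT}
a=\frac{b-w}{\sqrt2},\qquad T=\frac{b+w}{\sqrt2},\qquad\text{so that}\qquad\tfrac12|b|^2-\tfrac12|w|^2=a\cdot T .
\end{equation}
Now add $\vartheta^1\vartheta^2F_\rho$ to the product, where $\rho=\epsilon_1|\Lambda^1\Lambda^2|$. For small $\epsilon_1$ this term is supported where $w$ is defined. It is smooth by $(*)$, and it tends to $0$ in $C^\infty$ with $\epsilon_1$.

The variables $J^i,\lambda^i,b$ remain constant along orbits. Suppose that an orbit approaches $\omega_0$. By Lemma~\ref{l:min}, each $(J^i,\lambda^i)$ lies over $\supp\vartheta$, with $|w^i|\le2\rho$. Over the closure of $\{0<\vartheta<1\}$, the derivative $\p_2\hat k$ is bounded away from $0$, also near the ends, and dominates the perturbation. Hence $\vartheta^1=\vartheta^2=1$ near the orbit. The angles conjugate to $\lambda_1^i$ and $b_i$ have mean velocity zero, which gives the last two equations in \eqref{e:three}. This contradicts Proposition~\ref{p:stir}. It remains to apply Lemma~\ref{l:trunc}.
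\end{proof}

\section{Restoring convexity}\label{s:conv}

From now on $H_0$ is truncated as at the beginning of Section~\ref{s:min}. A librating orbit is not minimizing, and a suitable force lowers its energy to second order. We use this gain to compensate for the non-convexity of $K$.

\begin{Lemma}\label{l:conv}
Every compact set $Z_0\subset Z$ has a neighbourhood $\mathcal U$ with the following property. Let $\phi(J,\lambda)$ take values in $[0,1]$ and have compact support in $\mathcal U$. Then there are a Hamiltonian $K_1$ that avoids $\omega_0$ and a quadratic polynomial $K_\infty(\mu)$ with positive definite Hessian, equal outside a compact set, such that for all large $N$ the Hamiltonian
$$
NH_0+G,\qquad G=\phi K_1+(1-\phi)K_\infty ,
$$
on $T^*\T^{13}$ becomes Tonelli after a compactly supported coordinate change that preserves $\lambda$.
\end{Lemma}

\begin{proof}
We work separately over the two halves of $Z_0$. For a function $b(x)$ and small $\sigma$, let $k_\sigma(J,\lambda)$ be the Hamiltonian $H_0+\sigma b$ expressed in its own action variable. Differentiating the area of $\{H_0+\sigma b\le E\}$ twice we find
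$$
\p_\sigma^2k_\sigma\big|_{\sigma=0}=-\frac1{2\pi}\,\p_J\bigl(\Pi\,\Var b\bigr),
$$
where $\Pi$ is the period and $\Var b$ the variance of $b$ along the orbit. We claim that this is negative on $Z_0$ if $b=e^{mx}$ on the arc from Lemma~\ref{l:pend}\,(ii) and $m$ is large.

At $J=0$ this is clear, since $\Var b=0<\p_J\Var b$. For $J>0$ it suffices to show that $\p_J\log\Var b\to\infty$ along every sequence in $Z_0$ as $m\to\infty$. In action-angle variables, $x=x_c(\lambda)+\varrho X(\varrho,\psi,\lambda)$ with $\varrho=\sqrt J$. The function $X$ is smooth, has a unique and non-degenerate maximum in $\psi$, and is a non-zero harmonic oscillation for $\varrho=0$. The turning point $x_+$ satisfies $\p_\varrho x_+\ge c>0$. If $m\varrho\to\infty$, Laplace's method gives $\p_\varrho\log\Var b=(2+o(1))\,m\,\p_\varrho x_+$. If $s=m\varrho$ stays bounded, then $\varrho\to0$ and $\Var b=e^{2mx_c}s^2W(s,\varrho,\lambda)$ with $W$ smooth and positive. By Parseval's identity, $W(s,0,\lambda)$ has non-negative Taylor coefficients in $s$, and so $\varrho\,\p_\varrho\log\Var b\ge2-o(1)$. The claim follows.

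Let $\mathcal U$ be a relatively compact neighbourhood of $Z_0$ in $\{J^2<A_2|\lambda_1|\}$ on which $\p_\sigma^2k_\sigma|_{\sigma=0}\le-c<0$. Let $\zeta(J,\lambda)$ be a cut-off function equal to $1$ on $\mathcal U$. Comparing the coordinates $(z,Y,\lambda)$ of $H_0$ and of $H_0+\sigma b$ we get symplectic embeddings $\Xi_\sigma$ with $k_\sigma\circ\Xi_\sigma^{-1}=H_0+\sigma b$. They preserve $\lambda$, and their domain can be taken to retract onto the $y$-torus. They therefore form a Hamiltonian isotopy, which we cut off away from $\mathcal U$. Call its Hamiltonian $W_\sigma$.

Suppose that $K$ is standard for $|\mu|\ge R$ and that $K_{\mu\mu}\ge-C_K$. Choose a convex radial function $\Theta(\mu)$ that vanishes for $|\mu|\le R$ and equals $|\mu|^2-\text{const}$ for $|\mu|\ge R+1$. Then $K_1=K+M\Theta$ avoids $\omega_0$ for every $M>0$, and equals a quadratic polynomial $K_\infty$ for $|\mu|\ge R+1$. We have
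\begin{equation}\label{e:G}
G_{\mu\mu}\ge-C_K\ \text{ everywhere},\qquad G_{\mu\mu}\ge2M\ \text{ off }\ \supp\phi\times\{|\mu|\le R+1\}.
\end{equation}

Now set $\bar\mu=N^{-1/2}\mu$ and $\Omega=\lfloor N^{3/4}\rfloor$, and consider the force
$$
s(\tau,\bar\mu)=B\,\chi(|\bar\mu|/c_0)\sum_{j=1}^{10}\bar\mu_j\cos j\tau,\qquad\tau=\Omega t .
$$
Let $\bar k(J,\lambda,\bar\mu)$ be the mean of $k_s$ over $\tau$. The first coordinate change is the time-one map of
$$
\frac N\Omega\,\zeta\int_0^{\Omega t}(k_s-\bar k)\,d\tau .
$$
It preserves $J,\lambda,\mu$, moves the angles conjugate to $\mu$ by $O(N^{1/2}/\Omega)$, and adds $N\zeta(k_s-\bar k)$ to the Hamiltonian. The second change is $\Xi_s$. It is completed symplectically by a shift of these angles of size $O(N^{-1/2})$, and it adds $\Omega\,\p_\tau s\,W_s$. Both changes preserve $K_\infty$, and they alter the compactly supported function $G-K_\infty$ by $o(1)$ in $C^2$ as $N\to\infty$. The new Hamiltonian is thus
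$$
NA+\Omega\,\p_\tau s\,W_s+G+o(1),\qquad
A=\bigl(H_0+\zeta(k_s-\bar k)\bigr)\circ\Xi_s^{-1}.
$$
As a function of $\tau$, $\bar\mu$ and the variables of $T^*\T^3$, the term $A$ does not depend on $N$. After division by $N$, the Hessian of the new Hamiltonian in $(p,\lambda,\bar\mu)$ is
\begin{equation}\label{e:hess}
D^2A+\begin{pmatrix}0&0\\0&G_{\mu\mu}\end{pmatrix}+o(1).
\end{equation}

Over $\supp\phi$ and for small $\bar\mu$,
$$
A=H_0+s\,b(x)-\tfrac14B^2|\bar\mu|^2\,\p_\sigma^2k_\sigma\big|_{\sigma=0}+O(|\bar\mu|^3).
$$
At $\bar\mu=0$ the matrix $D^2A$ is therefore block diagonal, with blocks $D^2H_0$ and at least $\frac12cB^2$. We choose $B$ with $\frac12cB^2>C_K$. Next we choose $c_0$ so small that the $(p,\lambda)$-block of $D^2A$ is uniformly positive everywhere, and then $M$ so large that adding $2M$ to the $\bar\mu$-block makes $D^2A$ uniformly positive. On $\{|\mu|\le R+1\}$ we have $\bar\mu\to0$ as $N\to\infty$. In view of \eqref{e:G}, the matrix \eqref{e:hess} is thus positive definite everywhere for large $N$.
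\end{proof}

\section{Proof of Theorem~\ref{t:main} and Corollary~\ref{c:finsler}}\label{s:proof}

Let $Z_0$ be obtained from $Z$ by removing the parts $J<J_*/4$ of the ends. In Lemma~\ref{l:conv} choose $\phi$ to be a function of $J$ alone near the ends, and equal to $1$ near all points of $Z$ other than those of the ends with $J<J_*/2$. Fix a neighbourhood $\mathcal V$ of $Z$ on which these two properties hold, and which near the ends is given by a neighbourhood of $\sigma_\pm$ in the variable $\lambda/J^2$. Let $\vartheta$ be a function of $(J,\lambda/J^2)$ that is supported near the ends, in $J<J_*$, and that equals $1$ on the part of $\mathcal V$ around the ends with $J\le J_*/2$. On the supports of $\phi$ and $\vartheta$, the gradient $\nabla k$ is bounded away from zero outside $\mathcal V$. We fix $N$ so large that Lemma~\ref{l:conv} applies and that $N\nabla k$ dominates $\nabla G$ there.

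Take four copies of $NH_0+G$, labelled by superscripts, and two rotors $\frac12|b|^2$. This system has $4\cdot13+2=54$ degrees of freedom. Near the ends of the copies $3$ and $4$ write $Nk=k^\circ(J,\lambda_2)-\frac12w^2$, and define $a,T$ by \eqref{e:aT} with $w=(w^3,w^4)$. Near the ends of the copies $1$ and $2$ put
$$
y=(Y_2^1,Y_2^2),\qquad P=(\lambda_2^1,\lambda_2^2).
$$
We now add the terms
\begin{equation}\label{e:add}
\alpha\lambda_2^1+\sum_{i=1}^2\vartheta^i\,c_if_i(\lambda_2^i)+\vartheta^1\vartheta^2\vartheta^3\vartheta^4F_\rho,\qquad
\rho=\epsilon_1\,(J^1J^2J^3J^4)^2 .
\end{equation}
Here $|c_1|=|c_2|$ is small, and near each end $c_i$ has the sign of $\lambda_2\,\p_2k$ from Lemma~\ref{l:pend}\,(iv). The function $F_\rho$ is the one belonging to these $c_i$. By $(*)$, the last two terms in \eqref{e:add} are smooth, and they are $C^2$-small if first $|c_i|$ and then $\epsilon_1$ are small. The first term is linear, and the coordinate changes of Lemma~\ref{l:conv} preserve it. After these changes the total Hamiltonian is therefore Tonelli.

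Let $\omega$ have the entry $\alpha$ for the angle $y_2^1$, the entries $\omega_0$ in each of the four factors $\T^{10}$, and zeros elsewhere. Suppose that an orbit approaches $\omega$. We work in the coordinates before the changes. In each copy, the pendulum either moves by $NH_0$, up to the added velocity $\alpha$, or it is librating with $J^i$ and $\lambda^i_1$ constant. Also $\lambda_2^i$ is constant, except that for $i=1,2$ it may vary within $[-\rho,\rho]$. By Lemma~\ref{l:pend}\,(i) and the choice of $N$, all four pendula lie in $\mathcal V$. If $\phi\equiv1$ along one of them, the corresponding factor $T^*\T^{10}$ moves by $K_1$, which avoids $\omega_0$. Hence all four lie near the ends with $J<J_*/2$. There $\vartheta^i=1$, and $G$ does not enter the equations for $(Y^i,\lambda^i)$.

Let $i\in\{1,2\}$. If $|\lambda_2^i|>\rho$, then $\lambda^i$ is constant, and we must have
$$
\p_1k=0\qquad\text{and}\qquad N\p_2k+c_if_i'(\lambda_2^i)=0 .
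$$
The sign of $c_i$ rules this out. Thus $|\lambda_2^i|\le\rho$ at all times. In this range the ridge is the straight segment $J^2\sigma_\pm$, and $\p_1k$ has a fixed non-zero sign on either side of it. Since $\lambda_1^i$ is constant and $\av{\dot Y_1^i}=0$, the point $\lambda^i$ lies on the segment, where $\nabla k=0$.

The variables $(y,P)$ therefore move by the Hamiltonian $\cH$ of Proposition~\ref{p:stir}, and $\av{\dot y}=(\alpha,0)$. As the angles conjugate to $\lambda_1^3,\lambda_1^4,b_1,b_2$ have mean velocity zero, the other two equations in \eqref{e:three} hold as well. This contradicts the proposition. Our Hamiltonian thus avoids $\omega$.

By Lemma~\ref{l:trunc} we may assume that outside a compact set it is a quadratic polynomial $h(p)$ with positive definite Hessian. The same lemma allows us to add free rotors if $n>54$. Since $\omega/\alpha$ is a primitive integer vector, an automorphism of $\T^n$ takes $\omega$ to $(\alpha,0,\dots,0)$. Finally, for $|p|\ge1$ we add
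$$
\bigl(1-\chi(L^{-1}\log|p|)\bigr)\bigl(\tfrac12|p|^2-h(p)\bigr).
$$
For large $L$ this preserves convexity, and it affects only orbits with large constant velocity. Theorem~\ref{t:main} follows. \qed

\begin{proof}[Proof of Corollary~\ref{c:finsler}]
Let $H$ be the Hamiltonian of Theorem~\ref{t:main} on $T^*\T^{n-1}$, standard for $|p|\ge R$. We view time as a further angle $q_0$ with momentum $p_0$. For large $c$ there is a centrally symmetric, positively curved closed hypersurface in $\R^n$ that contains the cap $\{p_0+\frac12|p|^2=c,\ |p|\le R+|\alpha|+1\}$. It is the unit sphere of a norm $F_0$. Over each point of $\T^n$ replace this cap by $\{p_0+H=c\}$, and the opposite cap by its reflection in the origin. We obtain the dual norm $F$ of a reversible Finsler metric. The geodesics belonging to the two caps are the graphs of the orbits of $H$, traversed forwards or backwards. The other geodesics are straight lines not parallel to $\omega$. This proves (i).

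For (ii), consider
$$
\widetilde H=\tfrac12F_0^2+\tfrac12\,\chi(L^{-1}\log F_0)\,(F^2-F_0^2),
$$
which has positive definite Hessian off the zero section if $L$ is large. Where $\chi$ vanishes, we smooth $\widetilde H$ near the zero section and change it to the standard Hamiltonian at infinity, keeping it a strictly convex function of the momenta alone. These changes affect only orbits with very small or very large constant velocity. The cones over the two caps are invariant, and on the rest of these cones $|\dot q_0|$ is comparable to $\widetilde H^{1/2}$, uniformly in $L$. An orbit approaching $\omega$ would therefore lie where $\widetilde H=\frac12F^2$, contradicting (i). Since $\widetilde H$ has bounded second derivatives and uniformly positive Hessian in the momenta, its time-$\tau$ map is a positive definite twist map for small $\tau$.
\end{proof}

\end{document}
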